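\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[parfill]{parskip}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}

\def\ma{\mathfrak{a}}
\def\mb{\mathfrak{b}}
\def\mc{\mathfrak{c}}
\def\md{\mathfrak{D}}
\def\mg{\mathfrak{g}}
\def\mh{\mathfrak{h}}
\def\mi{\mathfrak{i}}
\def\mk{\mathfrak{k}}
\def\ml{\mathfrak{l}}
\def\mm{\mathfrak{m}}
\def\mn{\mathfrak{n}}
\def\mq{\mathfrak{q}}
\def\mr{\mathfrak{r}}
\def\ms{\mathfrak{s}}
\def\mt{\mathfrak{t}}
\def\uu{\mathfrak{u}}
\def\mz{\mathfrak{z}}
\def\fsl{\mathfrak{sl}}
\def\fgl{\mathfrak{gl}}
\def\fsp{\mathfrak{sp}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}

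\begin{document}

\title[Kac's divisibility conjecture]{Kac's divisibility conjecture for Lie algebras of algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mg$ be the Lie algebra of a linear algebraic group in characteristic $p>0$, and let $2d(\chi)$ be the codimension of the stabilizer of $\chi\in\mg^*$ in $\mg$. Kac conjectured that $p^{d(\chi)}$ divides the dimension of every $\mg$-module with $p$-character $\chi$, whether or not the group is reductive. We prove the conjecture for all closed subgroups of $GL_n$ with $n\le p$, and show that it fails for some closed subgroup whenever $n>p$. For subgroups of a simply connected simple group in odd good characteristic, the exact threshold is the Coxeter number. By splitting off oscillator modules, we also put the simple modules with a given $p$-character in bijection with those of a reductive Lie algebra. This bijection exists for every connected group whose reductive quotient has Coxeter number at most $(p+1)/2$.
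\end{abstract}

\maketitle

\section{Introduction}

Parabolic subalgebras, centralizers of nilpotent elements, truncated current algebras and symplectic oscillator algebras all come from algebraic groups which are not reductive. In positive characteristic, much less is known about the dimensions of their simple modules than in the reductive case.

Each simple module over a restricted Lie algebra $\mg$ has a $p$-character $\chi\in\mg^*$. Write $2d(\chi)$ for the rank of the alternating form $\chi([x,y])$ on $\mg$. The second Kac--Weisfeiler conjecture \cite{WK}, proved by Premet \cite{P}, says that $p^{d(\chi)}$ divides the dimension of the module when $\mg$ comes from a reductive group satisfying the standard hypotheses. Premet and Topley \cite{PT} showed that the dimension $p^{d(\chi)}$ is then attained, answering a question of Kac, Humphreys and Premet. In his review of Premet's paper, Kac \cite{K} conjectured that the divisibility holds for the Lie algebra of every algebraic group; see also \cite{CT}.

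In this paper, we determine exactly for which $n$ and $p$ Kac's conjecture holds for all closed subgroups of $GL_n$. The answer is $n\le p$.

Outside the reductive case, the following is known. The simple modules of completely solvable algebras were described in \cite{WK}. Premet and Skryabin \cite{PS} found a deformation method which is suited to linear forms that are conjugate to their nonzero multiples. Chaffe and Topley \cite{CT} proved the divisibility for certain $p$-characters of truncated current algebras, and for all $p$-characters of truncated currents on $\fsl_2$ when $p>2$. Martin, Stewart and Topley \cite{MST} treated all restricted subalgebras of $\fgl_n$ for $p\gg n$, but their theorem concerns the largest dimension of a simple module, not divisibility. The recent preprint \cite{X} belongs to the same circle of questions. We have not been able to compare its statements with ours, and we claim no priority for the elementary example in Proposition \ref{example}.

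Our starting point is the isomorphism of Liu and Zhao \cite[Proposition 3]{LZ}. At nonzero central charge, it writes the enveloping algebra of the complex symplectic oscillator algebra as the tensor product of $U(\fsp_{2n})$ and a Weyl algebra. We use a modular form of this isomorphism in alternation with induction from stabilizers. Such an alternation is the pattern of Duflo's Mackey theory \cite{D} in characteristic zero, and the induction step is classical in characteristic $p$ as well \cite{WK,Mi,SF}. Two things have to be controlled here. The weight of an abelian ideal need not be the restriction of the $p$-character, and a stabilizer need not be the Lie algebra of a smooth group. For the second point we rely on Serre's idea of saturation \cite{Ser,BDP}.

Section \ref{sec2} fixes the notation and lists the known results that we use.

In Section \ref{sec3} we establish the oscillator isomorphism for reduced enveloping algebras (Proposition \ref{osc}) and two further operations which preserve the set of simple modules. In Section \ref{sec4} we show that the stabilizers occurring in these operations stay in a class of Lie algebras that we call admissible (Proposition \ref{closure}).

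The main results are in Section \ref{sec5}. Theorem \ref{reduction} reduces the simple modules of an admissible Lie algebra to those of a reductive one. Theorem \ref{groups} gives intrinsic conditions on a group under which Kac's conjecture holds and the dimension $p^{d(\chi)}$ is attained. These conditions put no bound on the dimension of the unipotent radical. They hold for every closed connected subgroup of a reductive group with Coxeter number less than $p$, for instance for parabolic subgroups and centralizers. Theorem \ref{sharp} gives the exact thresholds for subgroups of $GL_n$ and of simple groups.

The ground field $k$ is algebraically closed of characteristic $p>0$. Algebraic groups and their closed subgroups are affine and smooth. Lie algebras and modules are finite dimensional.

\section{Definitions and notations}\label{sec2}

\subsection{Reduced enveloping algebras}
For generalities on restricted Lie algebras we refer to \cite{SF}. Let $\mg$ be a restricted Lie algebra and $\chi\in\mg^*$. The algebra
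$$U_\chi(\mg)=U(\mg)/\langle x^p-x^{[p]}-\chi(x)^p\mid x\in\mg\rangle$$
has dimension $p^{\dim\mg}$. Let $\Irr(\mg,\chi)$ be the set of isomorphism classes of its simple modules. We keep the letter $\chi$ for the forms induced on subalgebras and on quotients. Set
$$B_\chi(x,y)=\chi([x,y]),\qquad d(\chi)=d(\mg,\chi)=\tfrac12\operatorname{rank}B_\chi .$$
The symbol $\perp$ refers to $B_\chi$, so $\mg^\perp$ is the stabilizer of $\chi$ in $\mg$. We say that \emph{Kac's conjecture holds for} an algebraic group $G$ if $p^{d(\chi)}$ divides the dimension of every $U_\chi(\Lie G)$-module, for every $\chi$. If the orbit map of $\chi$ is separable, then $2d(\chi)=\dim G\chi$. We return to the formulation by orbits at the end of the paper.

An element $x$ is \emph{nilpotent} if some iterate of the $p$-map kills it. A subalgebra or an ideal is \emph{unipotent} if it is restricted and consists of nilpotent elements. The largest unipotent ideal $\uu(\mg)$ acts as zero on every simple restricted module. A \emph{torus} in $\mg$ is an abelian restricted subalgebra consisting of semisimple elements. Every torus is isomorphic to the Lie algebra of an algebraic torus.

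\subsection{Reductive groups}
For a connected group $G$, let $h(G)$ be the largest Coxeter number of a simple factor of $G/R_u(G)$, with $h(G)=1$ if $G$ is solvable. Let $N_G$ be the unipotent radical of a Borel subgroup and $\mn_G=\Lie N_G$. We write $\cl$ for the nilpotency class. If $S$ is connected reductive, Chevalley's relations give
\begin{equation}\label{class}
\min(h(S)-1,p)\le \cl(\mn_S)\le h(S)-1 .
\end{equation}
Indeed, there is equality on the right if $p\ge5$, or if $p=3$ and there is no factor $G_2$. The class is at least $3$ for $G_2$ when $p=3$, and it is at least $2$ whenever there are two adjacent simple roots.

For a closed connected subgroup $H\subset S$, the algebra $\mn_H$ is conjugate into $\mn_S$ and maps onto $\mn_{H/R_u(H)}$. So (\ref{class}) shows that
\begin{equation}\label{mono}
h(H)\le h(S)\qquad\text{if } h(S)\le p .
\end{equation}

Now let $S$ be connected reductive with $h(S)<p$, and let $\ms=\Lie S$. Let $\rho$ be half the sum of the positive roots and $2\rho^\vee$ the sum of the positive coroots. We use the following known facts.

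\begin{enumerate}[(R1)]
\item We have $\ms=\mz\oplus\ms'$, where the center $\mz$ is a torus and $\ms'=[\ms,\ms]$ is a direct sum of simple restricted ideals with nondegenerate Killing form. Hence the derivations of $\ms'$ are inner, and its central extensions split as Lie algebras. Without changing $\ms$, we may take $S$ to be the product of a torus and a simply connected semisimple group. We do so when discussing $\ms$-modules.

\item The centralizer in $\ms$ of a semisimple element is the Lie algebra of a connected reductive subgroup \cite{Bo}. Every unipotent subalgebra of $\ms$ is conjugate into $\mn_S$, since $p$ is not a torsion prime \cite{LMT}.

\item Give $\mn_S$ the group law defined by the Campbell--Hausdorff formula. There is an isomorphism of algebraic groups $\exp:\mn_S\to N_S$ whose differential is the identity and which sends $te_\alpha$ to the root element $x_\alpha(t)$. This is due to Serre; see \cite[\S5]{Sei}.

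\item The simple restricted $\ms$-modules are the restrictions of the simple $S$-modules $L(\lambda)$ with $\lambda$ restricted. If $\langle\lambda+\rho,\beta^\vee\rangle\le p$ for all positive roots $\beta$, then $L(\lambda)$ is the induced module $H^0(\lambda)$. See \cite[II.3.15, II.5.6]{J1}.

\item Let $S$ be semisimple and $\lambda$ dominant. If $\operatorname{Ext}^1_{U_0(\ms)}(k,H^0(\lambda))\ne0$, then $\lambda=p\nu-\alpha$ for a weight $\nu$ and a simple root $\alpha$. This is the degree one case of the Andersen--Jantzen formula \cite{AJ,KLT}.

\item For each $\eta\in\ms^*$, the dimension of every $U_\eta(\ms)$-module is divisible by $p^{d(\eta)}$ \cite{P}, and there is a module of dimension $p^{d(\eta)}$ \cite{PT}. Both theorems hold under the standard hypotheses of \cite{J2}, so they also apply to $GL_n$ for all $n$ and $p$.
\end{enumerate}

\subsection{Admissible Lie algebras}
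Let $h<p$ be a positive integer. A restricted Lie algebra $\mg$ is \emph{of type $h$} if $\mg/\uu(\mg)\cong\Lie S$ for a connected reductive group $S$ with $h(S)\le h$.

A restricted $\mg$-module $E$ is \emph{small} if, for each unipotent subalgebra $\mm\subset\mg$, every product of $p-1$ elements of $\mm$ annihilates $E$. Smallness passes to duals, to subquotients and to restricted subalgebras. If a unipotent ideal $\mi$ annihilates $E$, then $E$ is small over $\mg$ if and only if it is small over $\mg/\mi$.

\begin{defi}\label{adm}
A restricted Lie algebra $\mg$ is \emph{admissible} if it is of type $h$ for some $h<p$ and one of the following conditions holds.
\begin{enumerate}[$($a$)$]
\item $p\ge 2h-1$.
\item All composition factors of the $\mg$-module $\uu(\mg)$ are small.
\end{enumerate}
\end{defi}

We will also consider the condition
\begin{equation}\label{E}
x^{[p]}=0\quad\text{for every nilpotent } x\in\mg .
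\end{equation}
It is inherited by restricted subalgebras and by quotients by unipotent ideals.

\section{Removing the radical}\label{sec3}

In this section $\mg$ is any restricted Lie algebra and $\chi\in\mg^*$.

\subsection{The oscillator module}
Let $\md_m$ be the Weyl algebra on $t_1,\dots,t_m,\partial_1,\dots,\partial_m$ modulo the relations $t_i^p=\partial_i^p=0$. Its action on
$$F_m=k[t_1,\dots,t_m]/(t_1^p,\dots,t_m^p)$$
identifies $\md_m$ with $\End(F_m)$. The next statement is the modular form of \cite[Proposition 3]{LZ}. The additional point is that the $p$-character is preserved.

\begin{prop}\label{osc}
Let $p>2$. Let $\ma$ be an ideal of $\mg$ which is a Heisenberg algebra of dimension $2m+1$ with zero $p$-map. Suppose that its center $kz$ is central in $\mg$ and that $\chi(z)=1$. Set $V=\ma\cap\ker\chi$ and $\mh=V^\perp$. Then $\mh$ is a restricted subalgebra, $\mg=\mh\oplus V$, and
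$$U_\chi(\mg)/\langle z-1\rangle\cong \big(U_\chi(\mh)/\langle z-1\rangle\big)\otimes\md_m .$$
The map $L\mapsto L\otimes F_m$ is a bijection $\Irr(\mh,\chi)\to\Irr(\mg,\chi)$, and
$$d(\mg,\chi)=d(\mh,\chi)+m.$$
\end{prop}

\begin{proof}
The form $B_\chi$ is nondegenerate on $V$. This gives $\mg=\mh\oplus V$ and the formula for $d$. Since $\ma$ is an ideal, $\mh=\{x\in\mg\mid [x,V]\subset V\}$. So $\mh$ is a restricted subalgebra, and it acts on $V$ through $\fsp(V)$.

Using a symplectic basis, identify $V$ with the span of the $t_i$ and $\partial_i$ in $\md_m$, so that $vw-wv=B_\chi(v,w)$. The squares $v^2$, $v\in V$, span a Lie subalgebra of $\md_m$. By the formula $[v^2,w]=2B_\chi(v,w)v$, the adjoint action maps it isomorphically onto $\fsp(V)$. Let $f:\fsp(V)\to\md_m$ be the inverse map.

The element $f(X)^p-f(X^p)$ is the image of $X^p-X^{[p]}\in U(\fsp(V))$, so it depends $p$-semilinearly on $X$. It vanishes when $f(X)=v^2$, because then $X^2=0$ and $v^p=0$. Such $X$ span $\fsp(V)$. Hence
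\begin{equation}\label{restr}
f(X)^p=f(X^p)\qquad\text{for all } X\in\fsp(V).
\end{equation}

Define a linear map $\Phi:\mg\to (U_\chi(\mh)/\langle z-1\rangle)\otimes\md_m$ by
$$\Phi(x)=x\otimes1+1\otimes f(\ad x|_V),\qquad \Phi(v)=1\otimes v\qquad(x\in\mh,\ v\in V).$$
It is a Lie algebra homomorphism, since $[f(X),v]=Xv$ and $\Phi(z)=1$. By (\ref{restr}), we have $\Phi(x)^p-\Phi(x^{[p]})=\chi(x)^p$ for $x\in\mh$. The same equation holds on $V$, where all three terms vanish. So $\Phi$ induces a homomorphism from $U_\chi(\mg)/\langle z-1\rangle$. Its image contains $1\otimes\md_m$ and therefore all $x\otimes 1$, so it is surjective. Both algebras have dimension $p^{\dim\mg-1}$, so it is an isomorphism.

Finally, $z-1$ is central and $(z-1)^p=0$ in both reduced enveloping algebras. So $z-1$ annihilates their simple modules, and the bijection follows.
\end{proof}

\subsection{Abelian ideals}
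The next result is classical, see \cite{WK} and \cite[Chapter 5]{SF}. We include a proof of the form that we need.

\begin{prop}\label{abelian}
Let $\ma$ be an abelian ideal of $\mg$ with zero $p$-map. Set $\mh=\ma^\perp$, $\mi=\ma\cap\ker\chi$ and $r=\dim\mg/\mh$. Then $\mh$ is a restricted subalgebra and $\mi$ is a unipotent ideal of $\mh$. Induction gives a bijection $\Irr(\mh/\mi,\chi)\to\Irr(\mg,\chi)$ which multiplies dimensions by $p^r$, and
$$d(\mg,\chi)=d(\mh/\mi,\chi)+r .$$
\end{prop}

\begin{proof}
The algebra $\mh$ is the stabilizer of $\chi|_\ma\in\ma^*$. It is therefore restricted, it contains $\ma$, and $[\mh,\ma]\subset\mi$. The radical of $B_\chi$ on $\mh$ is $\mh^\perp=\ma+\mg^\perp$. It contains $\mi$ and has dimension $r+\dim\mg^\perp$. This gives the formula for $d$.

The elements $a-\chi(a)$, $a\in\ma$, commute and have zero $p$-th power in $U_\chi(\mh)$. So their common kernel on a nonzero $U_\chi(\mh)$-module is nonzero, and it is stable under $\mh$. Thus $\ma$ acts by $\chi$ on every $L\in\Irr(\mh,\chi)$, and $\Irr(\mh,\chi)=\Irr(\mh/\mi,\chi)$.

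Choose a basis $x_1,\dots,x_r$ of a complement of $\mh$, and $a_1,\dots,a_r\in\ma$ with $\chi([a_i,x_j])=\delta_{ij}$. The module $M=U_\chi(\mg)\otimes_{U_\chi(\mh)}L$ is the direct sum of the spaces $x^\beta\otimes L$, where $0\le\beta_i<p$. Modulo terms of degree at most $|\beta|-2$, we have
$$(a_i-\chi(a_i))(x^\beta\otimes w)\equiv\beta_i\,x^{\beta-\epsilon_i}\otimes w ,$$
where $\epsilon_i$ is the $i$-th unit vector. Hence the common kernel of the $a-\chi(a)$ on $M$ is $1\otimes L$. Every nonzero submodule meets this kernel, so $M$ is simple, and $M$ determines $L$. Conversely, a simple $U_\chi(\mg)$-module contains some $L\in\Irr(\mh,\chi)$, so it is isomorphic to the corresponding $M$.
\end{proof}

\subsection{Changing the $p$-map}
Both propositions require an ideal with zero $p$-map. The following lemma allows us to arrange this. It is the only step of the reduction in which we lose track of $d(\chi)$.

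\begin{lemma}\label{change}
Let $\mc$ be the intersection of $\uu(\mg)$ with the center of $\mg$. Let $\phi:\mg\to\mc$ be a $p$-semilinear map with $\phi(x)=x^{[p]}$ for $x\in\mc$. Let $\mg'$ be the Lie algebra $\mg$ with the $p$-map $x\mapsto x^{[p]}-\phi(x)$.
\begin{enumerate}[$($a$)$]
\item We have $\uu(\mg')=\uu(\mg)$, and $\mg'$ is admissible if $\mg$ is.
\item There is $\chi'\in\mg^*$ with $\Irr(\mg',\chi')=\Irr(\mg,\chi)$. It satisfies $\chi'(x)=\chi(x)$ whenever $\phi(x)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Subtracting a $p$-semilinear map with central values from a $p$-map gives a $p$-map. The new one vanishes on $\mc$ and agrees with the old one modulo $\mc$. So $\uu(\mg)$ remains unipotent, and the restricted algebra $\mg/\uu(\mg)$ is unchanged. Both assertions follow.

(b) Since the $p$-map is nilpotent on $\mc$, there is a unique $\lambda\in\mc^*$ with $\lambda(x)^p-\lambda(x^{[p]})=\chi(x)^p$ for $x\in\mc$. Define $\chi'$ by
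$$\chi'(x)^p=\chi(x)^p+\lambda(\phi(x)).$$
Then $\chi'|_\mc=\lambda$. By Schur's lemma, $\mc$ acts by $\lambda$ on every module in either of the two sets. On a module where $\mc$ acts by $\lambda$, the defining relations of $U_\chi(\mg)$ and of $U_{\chi'}(\mg')$ coincide.
\end{proof}

\section{The structure of stabilizers}\label{sec4}

\subsection{Subalgebras of reductive Lie algebras}
In this subsection $S$ is connected reductive, $h(S)\le h<p$ and $\ms=\Lie S$. The first lemma is a Lie algebra version of the structure theorem for infinitesimally saturated subgroups in \cite{BDP}. We give a direct proof.

\begin{lemma}\label{sat}
Let $E$ be an $S$-module all of whose weights $\mu$ satisfy $\langle\mu,2\rho^\vee\rangle<p$. For any subspaces $E''\subset E'\subset E$, the restricted Lie algebra
$$\mq=\{x\in\ms\mid xE'\subset E''\}$$
is of type $h$.
\end{lemma}

\begin{proof}
Let $H$ be the identity component of the closed subgroup $\{g\in S\mid (g-1)E'\subset E''\}$, and let $\mk=\Lie H$. Then $\mk\subset\mq$.

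\noindent{\bf Claim 1:} Every nilpotent element of $\mq$ lies in $\mk$.

By Weyl group symmetry, the numbers $\langle\mu,2\rho^\vee\rangle$ lie between $1-p$ and $p-1$. A positive root raises them by at least $2$. So every product of $p$ elements of $\mn_S$ annihilates $E$, and so do the divided powers $e_\alpha^{(j)}$ with $j\ge p$. It follows that
$$x\mapsto\sum_{j<p}\frac{x^j}{j!}$$
is a homomorphism from the group $\mn_S$ of (R3) to $GL(E)$. It agrees with the action of $\exp x$ on each root subgroup, hence everywhere. A nilpotent $x\in\mq$ lies in $\mn_S$ for a suitable Borel subgroup. The formula then shows that $\exp(tx)\in H$ for all $t\in k$, so $x\in\mk$.

\noindent{\bf Claim 2:} If $t,x\in\ms$ and $[t,x]=ax$ with $a\ne0$, then $x$ is nilpotent.

Since $(\ad x)^2t=0$, the element $t$ commutes with $x^{[p]}$ and its iterated $p$-th powers. These span a space containing the semisimple part $x_s$ of $x$. So $t$ and $x$ lie in the centralizer $\ml$ of $x_s$, and $x\in[\ml,\ml]$. By (R2), (\ref{mono}) and (R1), the algebra $[\ml,\ml]$ is restricted and has zero center. It contains $x_s$ as a central element, so $x_s=0$.

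Let $\mt$ be a maximal torus of $\mq$. By Claim 2, the weight vectors of nonzero weight for $\mt$ are nilpotent. An element of $\mq$ centralizing $\mt$ has its semisimple part in $\mt$. So Claim 1 gives
$$\mq=\mt+\mk,\qquad [\mt,\mq]\subset\mk .$$
In particular $\mk$ is an ideal of $\mq$. Set $\mr=\Lie R_u(H)$. By (\ref{mono}) we have $h(H)\le h$, so (R1) gives $\mk/\mr=\mz_1\oplus\mk'$, with $\mz_1$ the center and $\mk'$ the derived algebra. Let $\mb\subset\mk$ be the preimage of $\mz_1$.

\noindent{\bf Claim 3:} $[\mt,\mb]\subset\mr$.

Let $D=\ad t$ with $t\in\mt$. The space $\mr+D\mr$ is an ideal of $\mk$. By (\ref{class}), every bracket of $p-1$ elements $r_i\in\mr$ is zero. Apply $D^{p-1}$ to such a bracket. Each term with an undifferentiated factor lies in $\mr$, so
$$(p-1)!\,[Dr_1,[Dr_2,\dots,[Dr_{p-2},Dr_{p-1}]\dots]]\in\mr .$$
(For $p=2$ we simply have $\mr=0$.) Thus $(\mr+D\mr)/\mr$ is a nilpotent ideal of $\mk/\mr$, and $D\mr\subset\mb$. Next,
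$$[\mk,D\mb]\subset D[\mk,\mb]+[D\mk,\mb]\subset D\mr+\mr\subset\mb .$$
As $\mk/\mb$ has zero center, we get $D\mb\subset\mb$. By Claim 2, the space $[\mt,\mb]$ is now spanned by nilpotent elements of $\mb$. These lie in $\mr$ because $\mb/\mr$ is a torus. This proves Claim 3.

So $\mr$ is a unipotent ideal of $\mq$, and $\mk'$ is an ideal of $\mq/\mr$. Since $\mk'$ has zero center and only inner derivations, $\mq/\mr$ is the direct sum of $\mk'$ and its centralizer. This centralizer is a restricted ideal isomorphic to $(\mq/\mr)/\mk'$. The latter algebra is spanned by the commuting images of $\mt$ and $\mz_1$, so it is a torus. Hence $\mr=\uu(\mq)$ and $\mq$ is of type $h$.
\end{proof}

For related results on normalizers in the range of the next lemma, see \cite{HS}.

\begin{lemma}\label{all}
If $p\ge2h-1$, then every restricted subalgebra $\mq$ of $\ms$ is of type $h$.
\end{lemma}

\begin{proof}
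The weights of the adjoint module satisfy $\langle\mu,2\rho^\vee\rangle\le2h-2<p$. By Lemma \ref{sat} with $E'=E''=\mq$, the normalizer $\tilde\mq$ of $\mq$ is of type $h$. The algebra $\mq/(\mq\cap\uu(\tilde\mq))$ is a restricted ideal of $\tilde\mq/\uu(\tilde\mq)$. By (R1), it is the direct sum of a central torus and some of the simple ideals.
\end{proof}

\begin{lemma}\label{affine}
Let $M$ be a restricted $\ms$-module and $E\subset M$ a small simple submodule. If $v\in M$ and $\ms v\subset E$, then the stabilizer $\ms_v$ is of type $h$.
\end{lemma}

\begin{proof}
Write $E=L(\lambda)$ as in (R4). Since $p>h$, the negative simple root vectors generate the subalgebra spanned by all negative root vectors. So a lowest weight vector of $E$ is obtained from a highest weight vector by applying a product of negative simple root vectors. This product has $\langle\lambda,2\rho^\vee\rangle$ factors. By smallness,
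\begin{equation}\label{height}
\sum_{\beta>0}\langle\lambda,\beta^\vee\rangle=\langle\lambda,2\rho^\vee\rangle\le p-2 .
\end{equation}
If there is $v'\in E$ with $\ms(v-v')=0$, we apply Lemma \ref{sat} with $E'=kv'$ and $E''=0$, and we are done.

Otherwise $E+kv$ is a nonsplit extension of $k$ by $E$. Since $\mz$ is a central torus, it annihilates this extension, which is therefore nonsplit over $\ms'$. In particular $\ms'\neq0$ and $p\ge3$.

We check that $E=H^0(\lambda)$. Consider a simple factor with Coxeter number $h_0$ and highest coroot $\beta_0^\vee$. Then $\langle\rho,\beta_0^\vee\rangle=h_0-1<p$. If $\lambda$ is nonzero on this factor, join $\beta_0^\vee$ by a chain of $h_0-1$ positive coroots to a simple coroot on which $\lambda$ is positive. Each member of the chain pairs positively with $\lambda$, so
$$\langle\lambda+\rho,\beta_0^\vee\rangle\le\langle\lambda,2\rho^\vee\rangle+1<p .$$
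Thus (R4) applies.

By (R5), there is a simple root $\alpha$ with $\langle\lambda,\alpha^\vee\rangle\equiv-2 \pmod p$. By (\ref{height}), this number equals $p-2>0$, and $\lambda$ vanishes on every other positive coroot. So $\alpha$ belongs to a component of type $A_1$. We can write $\ms=\fsl_2\oplus\ms_0$, where $\ms_0E=0$ and $E$ is a nontrivial simple $\fsl_2$-module. For $y\in\ms_0$, the vector $yv\in E$ is killed by $\fsl_2$, so it is zero. Hence $\ms_v=\mq\oplus\ms_0$ for a restricted subalgebra $\mq$ of $\fsl_2$. Since $p\ge3$, Lemma \ref{all} shows that $\mq$ is of type $2$. Therefore $\ms_v$ is of type $h$.
\end{proof}

\subsection{Permanence of admissibility}

\begin{prop}\label{closure}
Let $\mg$ be admissible and $\uu=\uu(\mg)$. The following algebras are admissible.
\begin{enumerate}[$($a$)$]
\item The quotient of $\mg$ by a unipotent ideal.
\item A restricted subalgebra $\mh$ with $\mh+\uu=\mg$.
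\item The stabilizer $\mg_v$ of a vector $v$ in a restricted module, provided that $\mg v$ lies in a submodule $E$ whose dual is a composition factor of $\uu$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h$ be as in Definition \ref{adm} and $\ms=\mg/\uu$. In (a) and (b), the largest unipotent ideal of the new algebra is a subquotient of $\uu$, and the quotient by it is still $\ms$. So both cases are clear.

(c) For $x\in\mg$ and $y\in\uu$ we have $xyv=[x,y]v$, since $\uu E=0$. So $\uu v$ is a submodule of the simple module $E$. If $\uu v=E$, then $\mg_v+\uu=\mg$ and (b) applies.

Suppose that $\uu v=0$. Then $E+kv$ is a restricted $\ms$-module, and $\mg_v$ is the preimage of $\ms_v$. If $p\ge2h-1$, Lemma \ref{all} finishes the proof. Otherwise $E$ is small, and $\mg_v$ is of type $h$ by Lemma \ref{affine}. A composition factor of $\uu(\mg_v)$ is a subquotient either of a $\mg$-composition factor of $\uu$, or of $\uu(\ms_v)$. It remains to see that $\uu(\ms_v)$ is a small $\ms_v$-module. If $\mm\subset\ms_v$ is unipotent, then so is $\mm+\uu(\ms_v)$. By (R2) and (\ref{class}) this algebra has class at most $p-2$, which gives what we need.
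\end{proof}

\section{Simple modules and Kac's conjecture}\label{sec5}

\subsection{Reduction to reductive Lie algebras}

\begin{theorem}\label{reduction}
Let $\mg$ be admissible and $\chi\in\mg^*$.
\begin{enumerate}[$($a$)$]
\item There are a connected reductive group $Q$ with $h(Q)<p$, a linear form $\eta$ on $\mq=\Lie Q$, an integer $m\ge0$ and a bijection
$$\mathcal F:\Irr(\mq,\eta)\to\Irr(\mg,\chi)$$
such that $\dim\mathcal F(L)=p^m\dim L$ for all $L$.
\item If $\mg$ satisfies $(\ref{E})$, these data can be chosen so that $d(\chi)=m+d(\eta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove both parts by induction on $\dim\mg$. Let $\uu=\uu(\mg)$, and let $\mc$ be its intersection with the center. We will apply Lemma \ref{change} several times. When (\ref{E}) holds, we can and do take $\phi=0$ each time, so that neither the $p$-map nor $\chi$ is changed.

Extend the $p$-map of $\mc$ to a $p$-semilinear map $\phi:\mg\to\mc$. By Lemma \ref{change}, we may assume that the $p$-map vanishes on $\mc$. Then $\mc$ acts by $\chi$ on every simple $U_\chi(\mg)$-module. Dividing by $\mc\cap\ker\chi$ changes neither the simple modules nor $d(\chi)$. By Proposition \ref{closure}(a) and induction, we may therefore assume that $\mc=0$, or that $\mc=kz$ with $\chi(z)=1$. Further applications of Lemma \ref{change} preserve these assumptions.

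If $\uu\ne\mc$, choose an ideal $\ma$ of $\mg$ with $\mc\subset\ma\subset\uu$ such that $\ma/\mc$ is a simple $\mg$-module. Then $[\uu,\ma]\subset\mc$.

\noindent{\bf Case 1:} $\uu\ne\mc$ and $\ma$ is abelian.

For $a\in\ma$ we have $(\ad a)^2=0$. So the $p$-map sends $\ma$ into $\mc$, and it is $p$-semilinear on $\ma$. By Lemma \ref{change}, we may assume that it vanishes on $\ma$. Let $\mh$ and $\mi$ be as in Proposition \ref{abelian}. Then $\mh$ is the stabilizer of $v=\chi|_\ma\in\ma^*$, and $\mg v\subset(\ma/\mc)^*$. By Proposition \ref{closure}(c) and (a), the algebra $\mh/\mi$ is admissible.

If $\mh=\mg$ and $\mi=0$, then $[\mg,\ma]\subset\mi=0$, contrary to $\ma\ne\mc$. So $\dim\mh/\mi<\dim\mg$. Both assertions follow from the induction hypothesis and Proposition \ref{abelian}.

\noindent{\bf Case 2:} $\uu\ne\mc$ and $\ma$ is not abelian.

Here $[\ma,\ma]=\mc=kz$. The center of $\ma$ is an ideal of $\mg$ containing $\mc$, so it equals $\mc$. Thus $\ma$ is a Heisenberg algebra. The simple restricted module $\ma/\mc$ has dimension at least $2$, so $\mg/\uu$ is not a torus, and $p\ge3$.

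For $a\in\ma$ we have $(\ad a)^3=0$, so $a^{[p]}\in\mc$. The $p$-map is $p$-semilinear on $\ma$, because $\cl(\ma)=2<p$. By Lemma \ref{change}, we may assume that it vanishes on $\ma$. The subalgebra $\mh$ of Proposition \ref{osc} is proper, and it is admissible by Proposition \ref{closure}(b). Both assertions follow from the induction hypothesis and Proposition \ref{osc}.

\noindent{\bf Case 3:} $\uu=\mc$.

If $\mc=0$, we take $\mq=\mg$. Otherwise $\mg$ is a central extension of $\ms=\mz\oplus\ms'$ by $kz$. If $y\in\mg$ maps into $\mz$, then $(\ad y)^2=0$, so $y^{[p]}$ is central. The $p$-map is surjective on $\mz$, so the whole preimage of $\mz$ is central. This preimage is the direct sum of $kz$ and a torus $\tilde\mz$. By (R1), $\ms'$ lifts to a Lie subalgebra $\tilde\ms'$. Hence
$$\mg=\tilde\mz\oplus\tilde\ms'\oplus kz$$
as a Lie algebra.

Let $\phi(x)$ be the component of $x^{[p]}$ in $kz$. By Jacobson's formula $\phi$ is $p$-semilinear, and it vanishes on $\tilde\mz\oplus kz$. The nilpotent elements of $\ms'$ span $\ms'$, as one sees in each root subalgebra $\fsl_2$, and their lifts are nilpotent in $\mg$. So $\phi=0$ if (\ref{E}) holds. After applying Lemma \ref{change} to $\phi$, we have $\mg\cong\ms\oplus kz$ as a restricted Lie algebra, with $z^{[p]}=0$. We take $\mq=\ms$, $\eta=\chi|_\ms$ and $m=0$.
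\end{proof}

The bijection $\mathcal F$ is explicit. It is a composition of inflations, inductions and tensor products with oscillator modules, and these steps depend only on $(\mg,\chi)$ and the chosen ideals.

\begin{theorem}\label{groups}
Let $G$ be a connected algebraic group with $h(G)<p$, let $\mg=\Lie G$ and $\chi\in\mg^*$. Assume that $p\ge2h(G)-1$ or that $\cl(\mn_G)<p$.
\begin{enumerate}[$($a$)$]
\item The algebra $\mg$ is admissible. The least dimension of a simple $U_\chi(\mg)$-module is a power of $p$, and it divides the dimension of every $U_\chi(\mg)$-module.
\item If the $p$-map vanishes on $\mn_G$, this least dimension is $p^{d(\chi)}$. In particular, Kac's conjecture holds for $G$.
\end{enumerate}
All the hypotheses, including that of $($b$)$, hold if $h(G)<p$ and $G$ is a closed subgroup of a connected reductive group $S$ with $h(S)\le p$.
\end{theorem}

\begin{proof}
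By (R1), we have $\uu(\mg)=\Lie R_u(G)$, and $\mg$ is of type $h(G)$. By (R2) applied to $G/R_u(G)$, every unipotent subalgebra of $\mg$ is conjugate into $\mn_G$. Since $\uu(\mg)\subset\mn_G$, the module $\uu(\mg)$ is small when $\cl(\mn_G)<p$. So $\mg$ is admissible. Likewise, (\ref{E}) holds when the $p$-map vanishes on $\mn_G$.

By Theorem \ref{reduction} and (R6), the number $p^{m+d(\eta)}$ divides the dimension of every simple $U_\chi(\mg)$-module, and it is the dimension of one of them. This proves (a) and (b).

For the last assertion, $\mn_G$ is conjugate into $\mn_S$, which has class less than $p$ by (\ref{class}). The $p$-map is therefore $p$-semilinear on $\mn_S$. It vanishes on root vectors, so it is zero.
\end{proof}

\subsection{The exact range of the conjecture}
The hypothesis on the $p$-map in Theorem \ref{groups}(b) cannot be omitted, even for solvable groups and separable orbits.

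\begin{prop}\label{example}
Let $G=\gamma(k^*)C$, where $C$ is a connected commutative unipotent normal subgroup and $\gamma$ is a cocharacter. Suppose that $e\in\Lie C$ has $\gamma$-weight $a$ prime to $p$, and that $e^{[p]}\ne0$. Then $\Lie G$ has a one-dimensional module whose $p$-character $\chi$ satisfies $2d(\chi)=\dim G\chi=2$.
\end{prop}

\begin{proof}
Let $\mg=\Lie G$ and $t=d\gamma(1)$, and let $\mc=\Lie C=\bigoplus_i\mc_i$ be the weight decomposition. Then
$$\mg=kt\oplus\mc,\qquad [\mg,\mg]=\bigoplus_{p\nmid i}\mc_i,\qquad e^{[p]}\in\mc_{pa}.$$
So there is a linear form $\lambda$ on $\mg$ with $\lambda([\mg,\mg])=0$ and $\lambda(e^{[p]})=1$. It defines a one-dimensional module, whose $p$-character satisfies
$$\chi(e)^p=\lambda(e)^p-\lambda(e^{[p]})=-1 .$$
Hence $B_\chi(t,e)=-a\ne0$ and $2\le 2d(\chi)\le\dim G\chi$. On the other hand, $C$ acts trivially on $\mc^*$, so the image of $G\chi$ in $\mc^*$ has dimension at most $1$. The fibers of $\mg^*\to\mc^*$ are lines, so $\dim G\chi\le2$.
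\end{proof}

\begin{theorem}\label{sharp}
\begin{enumerate}[$($a$)$]
\item Kac's conjecture holds for all closed subgroups of $GL_n$ if and only if $n\le p$.
\item Let $S$ be a simply connected simple group, and let $p$ be odd and good for $S$. Kac's conjecture holds for all closed subgroups of $S$ if and only if $h(S)\le p$.
\end{enumerate}
\end{theorem}

\begin{proof}
It is enough to consider connected subgroups.

(a) Suppose that $n>p$. Let $e$ be the upper triangular nilpotent Jordan block of size $n$, so that $e^p\ne0$. Proposition \ref{example} applies with $C=1+ek[e]$, $\gamma(s)=\operatorname{diag}(s^n,\dots,s^2,s)$ and $a=1$.

Now let $n\le p$ and $G\subset GL_n$. By (\ref{mono}) we have $h(G)\le p$. If $h(G)<p$, Theorem \ref{groups} applies. If $h(G)=p$, then $G/R_u(G)$ has a factor of type $A_{p-1}$, since the other types have even Coxeter number at least $4$. So the derived group of $G$ has dimension at least $p^2-1$. As it lies in $SL_n$, we get $n=p$ and $G=GL_p$ or $G=SL_p$. The group $GL_p$ is covered by (R6).

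It remains to treat $L\in\Irr(\fsl_p,\chi)$. Extend $\chi$ to a form $\tilde\chi=\tr(X\,\cdot\,)$ on $\fgl_p$. The radical of $B_{\tilde\chi}$ is the centralizer of $X$.

If $X$ has a single Jordan block, this centralizer is $k[X]$, which lies in the hyperplane $\fsl_p$. Hence $d(\chi)=d(\tilde\chi)-1$. The $U_{\tilde\chi}(\fgl_p)$-module induced from $L$ has dimension $p\dim L$. By (R6), $p^{d(\chi)}$ divides $\dim L$.

Otherwise $X$ commutes with an idempotent $t\ne0,1$. Then $\tr t\neq0$, so $\fgl_p=\fsl_p\oplus kt$. The cocharacter $s\mapsto st+1-t$ fixes $\chi$, so it gives an action of $k^*$ on $U_\chi(\fsl_p)$. As $k^*$ is connected, this action passes to the simple quotient $\End(L)$. The resulting homomorphism $k^*\to PGL(L)$ lifts to $GL(L)$, which makes $L$ a $\mathbb Z$-graded module. Letting $t$ act by the degree extends $L$ to a simple $\fgl_p$-module. Its $p$-character differs from $\tilde\chi$ by a multiple of the trace, so it defines the same alternating form. By (R6), $\dim L$ is divisible by $p^{d(\tilde\chi)}$, and $d(\tilde\chi)\ge d(\chi)$.

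(b) If $h(S)<p$, use (\ref{mono}) and Theorem \ref{groups}. If $h(S)=p$, then $S=SL_p$ and (a) applies.

Suppose that $h(S)>p$. Let $e$ be the sum of the simple root vectors and $C$ the identity component of its centralizer in $S$. Since $e$ is regular nilpotent and $p$ is good, $C$ is commutative and unipotent \cite{SS}. We have $e\in\Lie C$. Indeed, $C=1+ek[e]$ in type $A$, and in the other types $p$ is very good, so centralizers are separable. By the order formula of \cite{Mc}, the least $i$ with $e^{[p]^i}=0$ is the least $i$ with $p^i\ge h(S)$. So $e^{[p]}\ne0$, and Proposition \ref{example} applies with $\gamma=2\rho^\vee$ and $a=2$.
\end{proof}

\noindent{\bf Remark:} The divisibility is often written with $\frac12\dim G\chi$ in place of $d(\chi)$. For arbitrary groups this number need not be an integer. For example, the matrices
$$\begin{pmatrix}s&0&0\\0&s^p&b\\0&0&1\end{pmatrix},\qquad s\in k^*,\ b\in k,$$
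form a group with abelian Lie algebra and with coadjoint orbits of dimension $1$. The two formulations agree for the reductions of a fixed group in almost all characteristics. To see this, let $\mathbf G$ be a smooth closed subgroup scheme of $GL_n$ over a finitely generated ring. The points of $(\Lie\mathbf G)^*$ with nonsmooth stabilizer form a constructible set. By Cartier's theorem it has no point of characteristic zero, so its image in $\operatorname{Spec}\mathbb Z$ is finite. Thus Theorem \ref{sharp}(a) also proves the formulation by orbits for all geometric fibers of $\mathbf G$ of sufficiently large characteristic.

To sum up, Kac's conjecture is false without a restriction on the characteristic, and Theorem \ref{sharp} gives the best restriction that can be stated in terms of an ambient general linear or simply connected simple group. We do not claim that the conditions of Theorem \ref{groups}(b) are necessary for an individual group. When $p\ge2h(G)-1$, a failure can only come from nilpotent elements with nonzero $p$-th power. Even then, the least dimension of a simple module is a power of $p$ dividing all the others, and the proof of Theorem \ref{reduction} computes it.

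\end{document}
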